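\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\title[The de Jong fundamental group of a curve determines the curve]{The de Jong fundamental group of a projective curve determines the curve and its base field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be smooth projective curves of any genus over complete algebraically closed extensions $K$ and $C$ of $\Qp$. We prove that a continuous homomorphism between their de Jong fundamental groups comes from a unique embedding $C\to K$ and non-constant morphism $X\to Y_K$, unless the closure of its image is topologically finitely generated. Thus the group determines both the curve and the field, even for $\PP^1_C$ and for elliptic curves. We also prove a version in which $X$ has arbitrary dimension.
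\end{abstract}

\maketitle

\section{Introduction}

Over an algebraically closed field of characteristic zero, the \'etale fundamental group of a smooth projective curve remembers only the genus. Anabelian theorems such as Mochizuki's \cite{M99} therefore work over an arithmetic field, where there is a Galois action, and they require the curve to be hyperbolic.

Over a complete algebraically closed extension $C/\Qp$, a smooth connected variety $Y$ has a much larger fundamental group $\Pi_Y=\pi_{1,\mathrm{dJ}}(Y^{\mathrm{an}})$, introduced by de Jong \cite{dJ}. For instance, the Lubin--Tate tower gives a surjection $\Pi_{\PP^1_C}\to \mathrm{SL}_2(\Qp)$ \cite[Proposition 7.4]{dJ}. Howe showed that $\Pi_Y$ is non-abelian for every non-trivial abelian variety, and that for a projective variety of positive dimension it changes when $C$ is replaced by an extension of sufficiently large cardinality \cite{H1,H2}. This raises the question of how much of the pair $(C,Y)$ the group remembers. We show that for curves it remembers everything, including the morphisms.

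Let $K/\Qp$ be a second complete algebraically closed extension and $X/K$ a smooth connected variety. By a \emph{non-constant morphism} $F\colon X\to Y$ we mean a continuous embedding $\tau\colon C\to K$ together with a non-constant $K$-morphism $X\to Y_K=Y\times_{C,\tau}K$. It induces a continuous homomorphism $F_*\colon\Pi_X\to\Pi_Y$, well defined up to conjugation.

\begin{theorem}\label{thm.main}
Let $X/K$ and $Y/C$ be smooth connected projective curves, and let $\alpha\colon\Pi_X\to\Pi_Y$ be a continuous homomorphism. The following are equivalent.
\begin{enumerate}
\item $\alpha$ is conjugate to $F_*$ for a non-constant morphism $F\colon X\to Y$.
\item The closure of the image of $\alpha$ is open.
\item The closure of the image of $\alpha$ is not topologically finitely generated.
\end{enumerate}
The morphism $F$, including $\tau$, is then unique. If $X=\PP^1_K$, these conditions hold for every non-trivial $\alpha$.
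\end{theorem}

Applying this to an isomorphism and its inverse gives the first part of the next statement. The other parts are special cases.

\begin{corollary}\label{cor.main}\hfill
\begin{enumerate}
\item Isomorphisms of topological groups $\Pi_X\cong\Pi_Y$, up to conjugation, correspond bijectively to pairs consisting of an isomorphism of topological fields $C\cong K$ and an isomorphism $X\cong Y_K$.
\item Non-trivial continuous homomorphisms $\Pi_{\PP^1_K}\to\Pi_{\PP^1_C}$, up to conjugation, correspond bijectively to pairs consisting of a continuous embedding $C\to K$ and an element of $K(t)\smallsetminus K$. In particular,
\[ \mathrm{Out}(\Pi_{\PP^1_{\mathbb{C}_p}})\cong\mathrm{PGL}_2(\mathbb{C}_p)\rtimes\mathrm{Gal}(\overline{\mathbb{Q}}_p/\Qp). \]
\item Two elliptic curves over $C$ have isomorphic de Jong fundamental groups if and only if a continuous automorphism of $C$ carries one $j$-invariant to the other.
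\end{enumerate}
\end{corollary}

\begin{remark}
Besides \cite{H1,H2}, the closest earlier results concern the tempered fundamental group of a hyperbolic curve over $\overline{\mathbb{Q}}_p$. Mochizuki recovered from it the graph of the stable reduction \cite{M06}. Lepage recovered the Berkovich topological space for curves with resolution of non-singularities, a property that he proved for Mumford curves \cite{L13} and that Mochizuki and Tsujimura proved in general \cite{MT}. These arguments, like the recent work \cite{OAI} on the $p$-adic section conjecture, rest on the many finite \'etale covers of a hyperbolic curve. They have no counterpart in genus $0$ or $1$, where the tempered group is trivial or abelian.
\end{remark}

\begin{question}
Is there an analog of Theorem \ref{thm.main} when $Y$ has higher dimension? In \S\ref{s.higher} we allow $X$ to have any dimension, but our use of trees requires $Y$ to be a curve.
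\end{question}

Here is the plan of the proof. A function $g$ on a covering of $Y$ defines a character $\chi_g$ through the equation $\log t=g$. The geometric Sen morphism of $\chi_g\circ\alpha$ is a differential $\sigma(g)$ on the corresponding covering of $X$. A priori $\sigma$ is only $\Qp$-linear, and the problem is to show that it is a derivation along a ring homomorphism. Fixed points of compact subgroups give a map $\phi$ on Berkovich points with $\|\sigma(g)\|_x\le c_0|g(\phi(x))|$. From this inequality we deduce a maximum principle for $\phi$. Combined with the positive capacity of $\Zp$, it forces $\sigma$ to be supported on the graph of a morphism.

We borrow several ideas. The study of $\Pi_Y$ through Lubin--Tate pullbacks and geometric Sen morphisms is from \cite{H1,H2}. The location of compact subgroups by actions on trees follows \cite{M06}, and differentials of $\Zp(1)$-torsors are used in \cite{L13}. The analytic part is modeled on Hartogs' theorem on pseudoconcave graphs and on the scarcity theorems of spectral theory \cite{Au}. We collect the tools in \S\ref{s.prelim} and prove Theorem \ref{thm.main} in \S\ref{s.proof}.

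\section{Preliminaries}\label{s.prelim}

We work with Berkovich spaces, normalize $|p|=1/p$, and trivialize $\Zp(1)$ over both $C$ and $K$. Affinoids are strictly affinoid, and $\|\cdot\|_A$ is the supremum norm on $A$. Curves are smooth, separated and without boundary. We use their standard structure theory freely \cite{ABBR,Du}. In particular, an affinoid $R$ in a curve has a finite boundary $\partial R$ consisting of type 2 points, and $\|h\|_R=\|h\|_{\partial R}$ for $h\in\cO(R)$. Until \S\ref{s.higher}, $X$ and $Y$ are as in Theorem \ref{thm.main}.

\subsection{The tower of coverings}
A morphism \emph{decomposes over} a domain $V$ of its target if its restriction to $V$ is a disjoint union of finite \'etale covers. It is a \emph{covering} if it decomposes over a neighborhood of each point. We use the following facts from \cite[Theorems 2.9, 2.10 and 4.2]{dJ}. The fiber functors at any two geometric points of $Y$ are isomorphic. Their automorphism group $\Pi_Y$ is Hausdorff, with a basis of open subgroups. Discrete $\Pi_Y$-sets correspond to disjoint unions of coverings, and continuous finite-dimensional $\Qp$-representations correspond to $\Qp$-local systems. We do not assume that a composite of coverings is a covering.

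The letter $U$ always denotes an open subgroup of $\Pi_Y$. Let $Y_U$ be the connected covering with fiber $\Pi_Y/U$, and let $V_U\subseteq Y_U$ be the preimage of $V\subseteq Y$. An element $\gamma\in\Pi_Y$ gives isomorphisms $Y_U\to Y_{\gamma U\gamma^{-1}}$. Thus $\Pi_Y$ acts on
\[ \tilde Y=\varprojlim_U|Y_U|\qquad\text{and}\qquad \cA=\varinjlim_U\cO(Y_U). \]

\begin{lemma}\label{lem.inj}
A natural transformation between fiber functors is injective. For $\tilde y\in\tilde Y$, the map $\Pi_Y/U\to|Y_U|$, $\gamma U\mapsto(\gamma^{-1}\tilde y)_U$, has finite fibers.
\end{lemma}
\begin{proof}
A natural transformation commutes with products and respects the complement of the diagonal in $S\times S$, for every $\Pi_Y$-set $S$. Hence it is injective. A lift of $\tilde y$ to a compatible system of geometric points defines such a transformation, which sends $\gamma U$ to a geometric point located at $(\gamma^{-1}\tilde y)_U$. Only finitely many elements of a geometric fiber are located at a given point.
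\end{proof}

\subsection{Approximation on infinitely many sheets}
Let $V\subseteq Y$ be a non-empty affinoid. Say that $U$ is \emph{adapted to $V$} if $Y_U$ decomposes over $V$ and no connected component of $Y_U\smallsetminus V_U$ is relatively compact. The second condition passes to smaller open subgroups.

\begin{lemma}\label{lem.adapted}
Suppose that $Y_U$ decomposes over $V$, and let $H\subseteq U$ be a compact subgroup. Then some $U'$ with $H\subseteq U'\subseteq U$ is adapted to $V$.
\end{lemma}
\begin{proof}
The Lubin--Tate local system $\mathbb{L}$ on $\PP^1_C$ has non-compact monodromy, so it has no lattice. Choose an open disc $D^+\ni0$ over which it has a lattice that is constant modulo $p$, and a smaller closed disc $D\ni 0$. The monodromy group $P$ over $D^+$ is pro-$p$. The annulus $D^+\smallsetminus D$ has the same monodromy group. Otherwise a quotient $P\to\mathbb{Z}/p$ would give a connected cover of $D^+$ that is split over the annulus, and it would extend to a finite \'etale cover of $\PP^1_C$. So a lattice over $\PP^1_C\smallsetminus D$ would extend to $\PP^1_C$, and there is none.

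Choose $r\colon Y\to\PP^1_C$ with a pole in each of the finitely many components of $Y\smallsetminus V$ and no pole in $V$. Scale it so that $r(V)\subseteq D$. Each component of $Y\smallsetminus V$ contains a component $O$ of $r^{-1}(\PP^1_C\smallsetminus D)$. A lattice in $r^*\mathbb{L}|_O$ would map $O$ onto a component of finite degree of the space of lattices in $\mathbb{L}|_{\PP^1_C\smallsetminus D}$. The sum of the lattices in this component would be a lattice over $\PP^1_C\smallsetminus D$. Thus $r^*\mathbb{L}$ has a lattice over $V$ but over no component of $Y\smallsetminus V$.

Let $U''$ be the stabilizer of an $H$-stable lattice in the fiber of $r^*\mathbb{L}$. Then $Y_{U''}$ decomposes over $V$. Taking sums of lattices again, we see that all its components over $Y\smallsetminus V$ have infinite degree. So $U'=U\cap U''$ works.
\end{proof}

\begin{lemma}\label{lem.runge}
Let $Z$ be a connected non-compact curve. Let $W=\bigsqcup W_i\subseteq Z$ be a locally finite disjoint union of connected affinoids such that $Z\smallsetminus W$ has no relatively compact component. Given $f_i\in\cO(W_i)$ and $\epsilon_i>0$, there is $g\in\cO(Z)$ with $\|g-f_i\|_{W_i}<\epsilon_i$ for all $i$. Moreover, $Z$ is Stein: it is exhausted by affinoids $A_k$ with $\cO(Z)$ dense in $\cO(A_k)$.
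\end{lemma}
\begin{proof}
We use three known facts. The curve $Z$ is countable at infinity \cite{LvdP}. Its compact strictly analytic domains are affinoid and embed in smooth projective curves \cite{FM,vdP}. If $A$ is an affinoid in a smooth connected projective curve $P$ and a finite set of classical points meets every component of $P\smallsetminus A$, then the rational functions with poles in this set are dense in $\cO(A)$ \cite[\S3.5]{Ra}.

It follows that $\cO(A')$ is dense in $\cO(A)$ whenever $A\subseteq A'$ are affinoids in $Z$ and $Z\smallsetminus A$ has no relatively compact component. Indeed, enlarge $A'$ so that it is connected and embed it in $P$. A component of $P\smallsetminus A$ contained in $A'$ would be a relatively compact component of $Z\smallsetminus A$, so the poles can be put outside $A'$.

Next, $Z$ has an exhaustion by affinoids $A_k$ such that each $W_i$ is contained in $A_k$ or disjoint from it, and $Z\smallsetminus(A_k\cup W)$ has no relatively compact component. To see this, start with any affinoid $A$. Each relatively compact component of $Z\smallsetminus(A\cup W)$ has a boundary point in $A$. Only finitely many branches leave $A$, so there are finitely many such components. Add their closures to $A$, and then add the finitely many $W_i$ that meet the result.

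Put $B_k=A_k\cup(W\cap A_{k+1})$. Every component of $Z\smallsetminus B_k$ contains a component of $Z\smallsetminus(A_k\cup W)$, so $\cO(A_{k+1})$ is dense in $\cO(B_k)$. Starting with $A_0=\emptyset$, choose $g_{k+1}\in\cO(A_{k+1})$ close to $g_k$ on $A_k$ and close to $f_i$ on each new $W_i$. Take the error less than $2^{-k}$ and less than $\epsilon_i/2$ for all $W_i\subseteq A_{k+1}$. Then $g=\lim g_k$ works. For the last assertion, construct the $A_k$ with $W=\emptyset$, and apply the first assertion with $W=A_k$.
\end{proof}

We will mostly apply this with $Z=Y_U$ and $W=V_U$, for $U$ adapted to $V$.

\subsection{Logarithmic characters and fixed points}
Put $r_0=p^{-1/(p-1)}$. The logarithm $\{|t-1|<1\}\to\mathbb{A}^1$ is a $\mu_{p^\infty}$-torsor. It decomposes over every closed disc and is trivial over the open disc of radius $r_0$. Its pullback by $g\in\cO(Y_U)$ therefore decomposes over every affinoid $V\subseteq Y$ over which $Y_U$ does, and so is a covering of $Y$. Hence there is $t\in\cA$ with $\log t=g$, and we obtain continuous characters
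\[ \bar\chi_g\colon U\to\mu_{p^\infty}=\Qp/\Zp,\quad\gamma\mapsto\gamma t/t,\qquad\quad \chi_g=(\bar\chi_{g/p^n})_n\colon U\to\varprojlim_p\Qp/\Zp=\Qp. \]
The map $g\mapsto\chi_g$ is $\Qp$-linear and kills $C$.

Let $H\subseteq\Pi_Y$ be a compact subgroup. The $U$ normalized by $H$ are cofinal, and $H$ acts on each such $Y_U$ through a finite quotient. Say that $y\in Y$ \emph{supports} $H$ if, for every such $U$ and every open $V\ni y$, the group $H$ stabilizes a component of $V_U$. In that case $y$ also supports the closed subgroups of $H$. A deck transformation of a trivial torsor that stabilizes a component is the identity, so:
\begin{itemize}
\item[(S)] Suppose that $y$ supports $H\subseteq U$. If the torsor of a continuous character $\psi\colon U\to\Qp/\Zp$ is trivial over $V_U$ for a neighborhood $V$ of $y$, then $\psi(H)=0$.
\end{itemize}

\begin{lemma}\label{lem.support}
Some point of $Y$ supports $H$. If only one does, then $H$ has exactly one fixed point in $\tilde Y$.
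\end{lemma}
\begin{proof}
Every open cover of $Y$ is refined by a finite one $\mathcal{V}$ without triple intersections. Attach to $Y_U$ the graph whose vertices are the components over members of $\mathcal{V}$ and whose edges are the components over their pairwise intersections. Gluing copies of these components according to the universal cover of the graph gives a Galois topological cover of $Y_U$. It is trivial over each of the components, so it is a covering $Y_{U'}$ of $Y$. If $H$ normalizes $U$, then it normalizes $U'$. It acts on the graph of $Y_{U'}$, which is a tree, through a finite quotient and without inversions. So its fixed points form a non-empty subtree.

If no point supported $H$, compactness of $Y$ would give $\mathcal{V}$ and $U$ with no stable vertex, a contradiction.

Suppose that only $y$ supports $H$. Then we can choose $\mathcal{V}$ and $U$ so that all stable vertices lie over one member $V$, an arbitrarily small neighborhood of $y$. Vertices over the same member are not adjacent, so the fixed subtree is a single vertex. Thus for a cofinal system of pairs $(V,U')$ there is exactly one stable component of $V_{U'}$, and these components form an inverse system. Their images in a fixed $Y_U$ eventually lie in one finite cover of a neighborhood of $y$. As they are connected, they converge to a point $y_U$ above $y$. Then $(y_U)_U$ is fixed by $H$. Any fixed point lies above $y$ and in all of these components, so it equals $(y_U)_U$.
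\end{proof}

\begin{proposition}\label{prop.fixed}
Let $H\subseteq\Pi_Y$ be a compact subgroup, and put $c_0=p/r_0$.
\begin{enumerate}
\item If $\chi_g(H\cap U)\ne0$ for some $U$ and $g\in\cO(Y_U)$, then $H$ has exactly one fixed point in $\tilde Y$.
\item If $H\subseteq U$ fixes $\tilde y$, then $|\chi_g(\gamma)|\le c_0|g(\tilde y_U)|$ for $\gamma\in H$ and $g\in\cO(Y_U)$.
\item If $H$ is a non-trivial pro-$p$ group, then $\chi_g(H)\neq0$ for some $U\supseteq H$ and $g\in\cO(Y_U)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Put $H_0=H\cap U$, and scale $g$ so that $\bar\chi_g(H_0)\ne0$. Suppose that $y_1\ne y_2$ support $H$. Choose disjoint affinoid neighborhoods $V_1,V_2$ over which $Y_U$ decomposes. By Lemma \ref{lem.adapted} we may assume that $U$ is adapted to $V_1\sqcup V_2$. Lemma \ref{lem.runge} gives $g'$ with $|g'-g|<r_0$ over $V_1$ and $|g'|<r_0$ over $V_2$. By (S), both $\bar\chi_{g'-g}$ and $\bar\chi_{g'}$ kill $H_0$, a contradiction. Now apply Lemma \ref{lem.support}.

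(2) If $|g(\tilde y_U)|<r_0$, the torsor of $\bar\chi_g$ is split at $\tilde y_U$, and $H$ fixes a point of this fiber. So $\chi_g(H)\subseteq\Zp$. The inequality follows by scaling by powers of $p$.

(3) Choose $U'$ normalized by $H$ and not containing it, and put $U=HU'$. There is a character $\psi\colon U\to\mu_p$ that is non-trivial on $H$. Let $y$ support $H$. Choose an affinoid neighborhood $V$ of $y$ over which $Y_U$ decomposes, with a function $z$ that is finite \'etale from $V$ to an affinoid in $\{|z|<r_0\}$. We may assume that $U$ is adapted to $V$. Let $W_i$ be the components of $V_U$.

Adjoining all $p$-power roots of $\exp(z)$ to $W_i$ gives an affinoid perfectoid space \cite[Example 4.4 and Lemma 4.5]{S13}. By almost purity \cite[Theorem 7.9]{S12}, the $\psi$-torsor over this space carries functions $s$ of trace $1$ and norm arbitrarily close to $1$. Let $\varsigma$ be a deck transformation corresponding to a generator $\zeta\in\mu_p$, and put $w=\sum_{j=0}^{p-1}\zeta^{-j}\varsigma^js$. Then
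\[ \varsigma w=\zeta w,\qquad \|w-1\|\le|\zeta-1|\,\|s\|<1. \]
Approximating $s$, we get such a $w$ after adjoining only a $p^{n_i}$-th root of $\exp(z)$. At that level $\log w$ is $\varsigma$-invariant, and $w$ identifies the $\mu_{p^\infty}$-torsor of $\psi$ with the logarithmic torsor of $\log w$.

Choose $g_1\in\cO(Y_U)$ with $\|g_1-z/p^{n_i}\|_{W_i}<r_0$ for all $i$. We are done unless $U_1=\ker\bar\chi_{g_1}$ contains $H$. This subgroup is again adapted to $V$, and $\exp(z)$ has a $p^{n_i}$-th root on each component $W'$ of $V_{U_1}$ above $W_i$. So on each $W'$ the torsor of $\psi$ is the logarithmic torsor of some $f_{W'}\in\cO(W')$. Choose $g_2\in\cO(Y_{U_1})$ with $\|g_2-f_{W'}\|_{W'}<r_0$ for all $W'$. By (S), $\bar\chi_{g_2}$ agrees with $\psi$ on $H$.
\end{proof}

\subsection{The geometric Sen morphism of a character}
A $\Qp$-torsor $\chi$ on a smooth space $T/K$ has a geometric Sen morphism $\kappa(\chi)\in\Omega^1(T)$; compare \cite{RC} and \cite[\S2.3]{H1}. We can define it as the image of $\chi$ in $R^1\nu_*\hat\cO\cong\Omega^1$, where $\nu$ is the projection from the pro-\'etale site to the \'etale site. It is $\Qp$-linear, compatible with pullback, and sends the Kummer torsor of a unit $v$ to $dv/v$ \cite[Proposition 3.23 and Lemma 3.24]{Ssur}. In particular, it sends the logarithmic torsor of $g$ to $dg$.

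Now let $T$ be a curve and $x\in T$ a type 2 point. Let $G_x$ be the absolute Galois group of $\cH(x)$. Its inertia subgroup $I_x$ is pro-$p$. For a point $x'$ above $x$ in a finite \'etale cover, $[\cH(x'):\cH(x)]$ is the degree of the map of residue curves, and the multiplicities of that map are the degrees along the branches at $x'$.

Choose a function $t$ near $x$ that lifts a separating element of the residue field. We norm $\Omega^1\otimes\cH(x)$ by $\|h\,dt\|_x=|h(x)|$. The derivation $d$ extends continuously to $\cH(x)$. All but finitely many branches at $x$ are open unit discs, each with a translate of $t$ as coordinate. A given $|h|$ is constant on almost all of them, with value $|h(x)|$.

\begin{lemma}\label{lem.sen}
We have $\|\kappa(\chi)\|_x\le\max_{G_x}|\chi|$. If $\kappa(\chi)=0$, then $\chi(I_x)=0$.
\end{lemma}
\begin{proof}
A $\Zp$-torsor on the disc $|t|\le r$ is given by units $v_n$ with $v_{n+1}=v_nw_n^{p^n}$ and $v_n(0)=w_n(0)=1$. On $|t|\le r'<r$ we have $|w_n-1|\le r'/r$. So there the $v_n$ converge to a unit $v$, and the torsor is the Kummer torsor of $v$. Also $|v'/v|\le1/r'$ there. Consequently a $\Zp$-torsor on the open unit disc satisfies $|\kappa/dt|\le1$, and it is trivial if $\kappa=0$.

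If $\chi(G_x)\subseteq\Zp$, then $\chi$ reduces to a $\Zp$-torsor near $x$, hence on almost all the discs at $x$. This gives the inequality, by scaling. If moreover $\kappa(\chi)=0$, its finite quotients are split on those discs, so their maps of residue curves are separable.
\end{proof}

\subsection{Bounded and tame homomorphisms}
Call $\alpha$ \emph{bounded} if every $\alpha^{-1}(U)$ has finite index; equivalently, its image is relatively compact. Call $\alpha$ \emph{tame} if it kills $I_x$ for every type 2 point $x\in X$.

\begin{lemma}\label{lem.tame}
If $\alpha$ is bounded or tame, the closure of its image is topologically finitely generated. It is trivial if $X=\PP^1_K$.
\end{lemma}
\begin{proof}
In the bounded case this closure is a quotient of $\pi_{1,\text{\'et}}(X)$.

Suppose that $\alpha$ is tame, and let $T\to X$ be a connected covering whose monodromy factors through $\alpha$. All its maps of residue curves are separable. A branch of degree $e$ induces the residue map $t\mapsto t^e$ at nearby type 2 points. So $p\nmid e$, and the maps of residue curves are tamely ramified.

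This allows us to prune. Suppose that $T$ is split outside a finite graph, and that $x$ is an end of the graph with residue curve $\PP^1$. The residue covers at $x$ are tame with at most one branch point, hence trivial. So $T$ is split at $x$ and along the start of the adjacent edge. At any type 2 point inside an edge the residue covers are tame with at most two branch points, hence of Kummer type. Thus the preimage of an open edge is a disjoint union of copies of it, each of constant degree. So we may delete $x$ and its edge.

First take an open disc over which $T$ decomposes, and a finite component over a closed subdisc. By semistable reduction, outside a finite tree it consists of finite \'etale maps between open discs. Such a map has degree $e$ prime to $p$, so its derivative has $e-1$ zeros, and $e=1$. Pruning the tree shows that $T$ is split over the disc.

Now fix a skeleton $\Sigma$ of $X$ without loop edges; for $\PP^1_K$ take a single point. By compactness there is a larger skeleton such that $T$ decomposes over every disc of its complement. Pruning it shows that $T$ is split outside $\Sigma$. Hence each component of $T$ over the open star of a vertex $v\in\Sigma$ contains exactly one point above $v$. Moreover, $G_v$ acts through the tame fundamental group of the residue curve punctured at the edges of $\Sigma$. That group is topologically finitely generated \cite[Exp.~XIII]{SGA1}, and it is trivial when $X=\PP^1_K$.

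Apply van Kampen's argument to the cover by stars, with paths chosen independently of $T$. The groups $G_v$, together with one loop for each edge outside a maximal tree, act transitively on the fiber of every such $T$. So their images generate a dense subgroup of $\alpha(\Pi_X)$.
\end{proof}

\subsection{Three analytic lemmas}
The first lemma contains the forms of the Hartogs and Harnack principles that we need; compare \cite{BR}.

\begin{lemma}\label{lem.potential}
Let $h_n$ be sections of a line bundle on a connected curve, with at most exponential growth on every affinoid. Put $v(x)=\limsup\frac1n\log|h_n(x)|$, using any local trivialization.
\begin{enumerate}
\item Given a point $x$, let $x_k=x$ if $x$ has type 2, and otherwise let $x_k$ be type 2 points converging to $x$ along a segment. If $v(x_k)\le-1$ for infinitely many $k$, then $v<0$ near $x$.
\item If $v=-\infty$ at one type 2 point, then $v=-\infty$ at all of them.
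\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to find an affinoid neighborhood of $x$ with $v<0$ on its boundary. For types 1 and 4, take a disc with boundary $x_k$. For types 2 and 3, use that $v$ is convex and bounded above on the closure of the skeleton of a small annulus. For type 3, the point $x$ is interior to such a skeleton, so $v<0$ on both sides of it. For type 2, we get $v<0$ near $x$ on each of the finitely many branches that are not discs.

(2) It suffices to treat two points in the interior of a small connected affinoid. If $h\ne0$ and $|h|\le1$ there, the function $-\log|h|$ is non-negative and concave on the edges of a skeleton containing both points. At an interior vertex $x$ its outgoing slopes along the skeleton have sum at most $0$. Each slope is at least $-c(-\log|h(x)|)$, with $c$ depending only on the skeleton, so each is at most $c'(-\log|h(x)|)$. Thus the values of $-\log|h|$ at the two points are comparable, with constants independent of $h$. Apply this to the $h_n$, rescaled.
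\end{proof}

\begin{lemma}\label{lem.bezout}
For $M\ge1$ and $0\le q<1$ there is $\epsilon>0$ with the following property. Let $S$ be an operator of norm at most $M$ on a non-archimedean normed space. If $\|S^n\lambda\|=O(q^n)$ and $\|(1-S)^n\lambda\|=O(\epsilon^n)$, then $\lambda=0$.
\end{lemma}
\begin{proof}
Choose $\ell$ with $Mq^\ell<1$, and then $\epsilon$ with $M^\ell\epsilon<1$. There are integer polynomials $A,B$ of degrees less than $k$ and $\ell k$ with $1=A(S)S^{\ell k}+B(S)(1-S)^k$. Apply this identity to $\lambda$ and let $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem.scalar}
Let $A$ be a commutative normed $\Qp$-algebra and $L/\Qp$ a complete field. Let $E$ be the Banach space of bounded $\Qp$-linear maps $A\to L$. Let $0\ne\lambda\in E$ and $z\in A$, and let $S$ be the operator on $E$ induced by multiplication by $z$. Suppose that
\[ \Big|\sum_{j=0}^n(-1)^j\binom nj\lambda(z^{n-j}b)\lambda(z^jb')\Big|\le\epsilon_n\|b\|\|b'\|\qquad(b,b'\in A), \]
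where $\epsilon_n^{1/n}\to0$. Then $\|(S-\theta)^n\lambda\|^{1/n}\to0$ for some $\theta\in L$.
\end{lemma}
\begin{proof}
Put $v(t)=e^{tS}\lambda\in E[[t]]$. Choose $b'$ with $\lambda(b')\neq0$, and put $\psi(t)=v(-t)(b')\in L[[t]]^\times$. Since $|n!|\ge p^{-n}$, the hypothesis implies that $w=\psi v$ is entire. The entire functions $w(t)(b)$, for $b\in A$, have a greatest common divisor, which does not vanish at $0$. Divide $\psi$ and $w$ by it. The Gauss norms $|\cdot|_r$ are multiplicative, so $w$ remains entire as an $E$-valued series. Now the $w(t)(b)$ have no common zero.

We have $Sw-w'=qw$ with $q=-\psi'/\psi$. Evaluating at all $b$ shows that $q$ is meromorphic without poles, hence entire. Furthermore $|q|_r\le\max(\|S\|,1/r)$. By Liouville's theorem $q$ is a constant $\theta$. So $w=e^{t(S-\theta)}\psi(0)\lambda$, and the assertion says exactly that this series is entire.
\end{proof}

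\section{Proof of Theorem \ref{thm.main}}\label{s.proof}

Let $X_U$ be the connected covering of $X$ attached to $\alpha^{-1}(U)$. Define
\[ \sigma\colon\cO(Y_U)\to\Omega^1(X_U),\qquad\sigma(g)=\kappa(\chi_g\circ\alpha). \]
These maps are $\Qp$-linear and kill $C$. They are compatible with shrinking $U$, and they are equivariant for $\Pi_X$, which acts on $\cA$ through $\alpha$. Most of this section is devoted to the following statement.

\begin{proposition}\label{prop.main}
Suppose that $\sigma\ne0$ and that $\alpha$ is not bounded. Then for all sufficiently small $U$ there are continuous ring homomorphisms $\theta\colon\cO(Y_U)\to\cO(X_U)$ with $\theta(C)\subseteq K$ and $\sigma=u\,d\circ\theta$, where $u\in\Zp^\times$. They are compatible with shrinking $U$ and are $\Pi_X$-equivariant.
\end{proposition}

We assume its hypotheses until \S\ref{ss.end}. We consider only $U$ for which there is $g_0\in\cO(Y_U)$ with $\sigma(g_0)\ne0$. As $X_U$ is connected, $\sigma(g_0)$ vanishes at no type 2 point.

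\subsection{A continuous map of Berkovich spaces}
A \emph{place} is a type 2 point $x\in X$ together with an algebraic closure of $\cH(x)$ and an isomorphism between the resulting fiber functor and the one defining $\Pi_X$. A place gives a homomorphism $G_x\to\Pi_X$, compatible points $x_U\in X_U$, and a $G_x$-equivariant embedding $\bigcup_U\cH(x_U)\subseteq\overline{\cH(x)}$.

By Lemma \ref{lem.sen} and Proposition \ref{prop.fixed}(1), applied to $g_0$, the group $\alpha(G_x)$ has a unique fixed point $\tilde y\in\tilde Y$. Put $\phi(x_U)=\tilde y_U$. Changing the place by $\gamma\in\Pi_X$ replaces $\tilde y$ by $\alpha(\gamma)\tilde y$, and the points of $X_U$ above $x$ are indexed by $\alpha^{-1}(U)\backslash\Pi_X/G_x$. So $\phi$ is a well-defined map from the type 2 points of $X_U$ to $Y_U$, compatible with $U$ and equivariant. Lemma \ref{lem.sen} and Proposition \ref{prop.fixed}(2) give
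\begin{equation}\label{eq.key}
\|\sigma(g)\|_x\le c_0|g(\phi(x))|\qquad\text{for } g\in\cO(Y_U)\text{ and }x\in X_U\text{ of type 2}.
\end{equation}

We note two consequences. First, $\phi(x)$ is not a classical point $a$, as we see by applying \eqref{eq.key} to $g_0-g_0(a)$. Second, $\phi$ is non-constant on $X_U$ for small $U$. Otherwise its values would form a point of $\tilde Y$ fixed by $\alpha(\Pi_X)$, and $\alpha$ would be bounded by Lemma \ref{lem.inj}. From now on $U$ is this small. We write $\bar\phi$ for the composite of $\phi$ with $Y_U\to Y$.

\begin{lemma}\label{lem.cont}
The map $\phi$ extends to a continuous map $X_U\to Y_U$.
\end{lemma}
\begin{proof}
Type 2 points are dense and $Y_U$ is regular, so it suffices to show that $\phi$ has a limit at every $x\in X_U$, where $x$ itself is allowed as an argument if it has type 2. Choose $x_k$ as in Lemma \ref{lem.potential}(1). We first prove:
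\begin{itemize}
\item[($*$)] Suppose that $Y_U$ decomposes over an affinoid $V$, and that $V_U=W\sqcup W'$ is a partition into unions of components. If $\phi(x_k)\in W$ for infinitely many $k$, then no type 2 point near $x$ maps into $W'$.
\end{itemize}
Coverings are open and germs of segments lift to them, so we may assume that $U$ is adapted to $V$. Choose $e\in\cO(Y_U)$ with $|e|\le p^{-2}$ on $W$ and $|e-1|\le p^{-2}$ on $W'$. By \eqref{eq.key}, the forms $h_n=\sigma(g_0e^n)$ satisfy the hypotheses of Lemma \ref{lem.potential}(1). So they tend to $0$ near $x$. At a type 2 point that maps into $W'$, however, \eqref{eq.key} gives $h_{p^m}\to\sigma(g_0)\ne0$. This proves ($*$).

Let $y$ be a cluster point of the $\bar\phi(x_k)$ in the compact space $Y$. Applying ($*$) to disjoint neighborhoods of $y$ and of any $y'\neq y$ shows that $y'$ is not a cluster value of $\bar\phi$ at $x$. So $\bar\phi$ tends to $y$ at $x$.

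Let $V$ be a small affinoid neighborhood of $y$. The $\phi(x_k)$ meet only finitely many components of $V_U$, since otherwise some partition would contradict ($*$). By ($*$) again, one component contains the images of all type 2 points near $x$. As $V$ shrinks, these components shrink to a point.
\end{proof}

\subsection{A maximum principle}
We next extend $\sigma$ to local functions. Suppose that $Y_U$ decomposes over an affinoid $V$ with interior $V^\circ$, and let $f\in\cO(V_U)$. Fix $U'\subseteq U$ adapted to $V$, and choose $g_n\in\cO(Y_{U'})$ converging to $f$ uniformly on $V_{U'}$. By \eqref{eq.key}, applied at boundaries of affinoids, the $\sigma(g_n)$ converge locally uniformly on $\bar\phi^{-1}(V^\circ)\subseteq X_{U'}$. The limit does not depend on the $g_n$.

This limit descends to $X_U$. Indeed, each component of $X_{U'}\times_{X_U}X_{U'}$ corresponds to some $\gamma\in\alpha^{-1}(U)$. On it the two pullbacks are the limits of $\sigma(g_n)$ and $\sigma(\alpha(\gamma)g_n)$, and $g_n-\alpha(\gamma)g_n\to0$ uniformly over $V$. We obtain a $\Qp$-linear extension
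\begin{equation}\label{eq.local}
\sigma\colon\cO(V_U)\to\Omega^1(\bar\phi^{-1}(V^\circ)),\qquad\|\sigma(f)\|_x\le c_x|f(\phi(x))|.
\end{equation}
Here $x$ has type 2, and $c_x$ depends on $x$ and $V$ but not on $f$.

\begin{lemma}\label{lem.classical}
If $\phi$ is non-constant on a connected open set $O\subseteq X_U$, then $\phi(O)$ contains a classical point.
\end{lemma}
\begin{proof}
Suppose not. The fibers of $Y_U\to Y$ are discrete, so $\bar\phi$ is non-constant on $O$. Choose a connected affinoid $R\subseteq O$ on which $\bar\phi$ is non-constant, so small that $\bar\phi(R)\subseteq V^\circ$ for an affinoid $V$ over which $Y_U$ decomposes. The set $\bar\phi(R)$ is infinite, so there is a type 2 point $x\in R$ with $\bar\phi(x)\notin\bar\phi(\partial R)$.

The points of $\bar\phi(R)$ define pairwise inequivalent absolute values on $C(Y)$. By weak approximation there is $e\in C(Y)$ with $|e-1|<1$ at $\bar\phi(x)$ and $|e|<1$ on $\bar\phi(\partial R)$. Its poles are classical, so they avoid the compact set $\bar\phi(R)$. Removing small discs from $V$, we may assume that $e\in\cO(V)$. By \eqref{eq.local}, $\sigma(g_0e^{p^m})$ tends to $0$ on $\partial R$, hence on $R$. At $x$ it tends to $\sigma(g_0)\neq0$, a contradiction.
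\end{proof}

\begin{lemma}\label{lem.max}
Let $D\subseteq Y_U$ be a closed disc that maps isomorphically to a disc over which $Y_U$ decomposes. Let $R\subseteq X_U$ be an affinoid with $\phi(R)\subseteq D^\circ$. Let $h\in\cO(R)$, and let $f$ be meromorphic on $D$ without poles on $\phi(R)$. Then $|h|\cdot|f\circ\phi|$ attains its maximum over $R$ on $\partial R$.
\end{lemma}
\begin{proof}
Remove small discs around the poles of $f$ to get an affinoid $D'$ with $\phi(R)$ in its interior. It is a component of $V_U$, where $V$ is its image. Extending by zero, we can apply \eqref{eq.local} to $\cO(D')$.

Let $m$ be the maximum on $\partial R$. Suppose that $\{|h||f\circ\phi|>m'\}$ is non-empty for some $m'>m$, and let $O$ be a component of it. It is open in $X_U$. If $\phi$ were constant on $O$, then $h$ would violate the ordinary maximum principle. So by Lemma \ref{lem.classical} there is $x_0\in O$ with $a=\phi(x_0)$ classical.

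For $x$ of type 2 near $x_0$, let $\lambda_x$ be the bounded map $g\mapsto\sigma(g)(x)$ on $\cO(D')$. Let $S$ be the operator on such maps induced by $f/f(a)$. Its norm is bounded independently of $x$. The maximum principle for the forms $h^n\sigma((f/f(a))^ng)$, together with \eqref{eq.local} on $\partial R$, gives
\[ \|S^n\lambda_x\|=O\Big(\Big(\frac{m}{|h(x)||f(a)|}\Big)^n\Big)=O\big((m/m')^n\big). \]
On the other hand, \eqref{eq.local} at $x$ gives $\|(1-S)^n\lambda_x\|=O(\epsilon_x^n)$, where $\epsilon_x$ is the absolute value of $1-f/f(a)$ at $\phi(x)$. Since $\epsilon_x\to0$ as $x\to x_0$, Lemma \ref{lem.bezout} gives $\lambda_x=0$ for $x$ close to $x_0$. This contradicts $\lambda_x(g_0)\neq0$.
\end{proof}

\subsection{The capacity estimate}
For $z,b,b'\in\cO(Y_U)$, consider the quadratic differential
\[ \delta_n(b,b')=\sum_{j=0}^n(-1)^j\binom nj\sigma(z^{n-j}b)\,\sigma(z^jb'). \]
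It is the image of $(z\otimes1-1\otimes z)^n(b\otimes b')\in\cO(Y_U)\otimes_{\Qp}\cO(Y_U)$ under $\sigma\otimes\sigma$. It is therefore unchanged when we translate $z$ by an element of $\Qp$. So it is small wherever $z\circ\phi$ is close to $\Zp$, and we now spread this smallness over the whole curve.

\begin{lemma}\label{lem.capacity}
Let $a\in\phi(X_U)$ be classical, and suppose that $z(a)=0$. For every type 2 point $x\in X_U$ there are a compact set $\Xi\ni\phi(x)$ and numbers $\epsilon_n$ with $\epsilon_n^{1/n}\to0$ such that
\[ \|\delta_n(b,b')\|_x\le\epsilon_n\|b\|_\Xi\|b'\|_\Xi\qquad(b,b'\in\cO(Y_U)). \]
\end{lemma}
\begin{proof}
We may assume that $z\ne0$. Choose a disc $D\ni a$ as in Lemma \ref{lem.max}. Choose an affinoid neighborhood $R$ of a point of $\phi^{-1}(a)$ such that $\phi(R)\subseteq D^\circ$ and $\Omega^1_R$ is trivial. The points of $\phi(\partial R)$ are not classical. After scaling by a power of $p$, we may therefore assume that $|z|\ge p$ on $\phi(\partial R)$. Fix a type 2 point $x_1\in R$ with $|z(\phi(x_1))|\le1$. The function
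\[ \rho(x')=\min_{j\in\Zp}|(z-j)(\phi(x'))| \]
is continuous on $R$, and $\rho(x_1)>0$.

Let $k\geq1$ satisfy $\rho(x_1)\ge p^{1-k}$. Choose an affinoid neighborhood $R_k$ in $R$ of $\{\rho\ge p^{1-k}\}$, contained in $\{\rho>p^{-k}\}$. Then $\Sigma_k=\partial R_k\smallsetminus\partial R$ is a finite set of type 2 points at which $\rho<p^{1-k}$.

Put $N=p^k$ and $Q=\prod_{j=0}^{N-1}(z-j)$. At any point, and for $1\le i\le k$, at most $p^{k-i}$ of the factors have absolute value less than $p^{1-i}$. On $\phi(R_k)$ all factors have absolute value at least $p^{-k}$. Since $\sum_{i=1}^kp^{k-i}\le N$, we get
\[ |Q|\ge p^{-N}\text{ on }\phi(R_k),\qquad|Q|\ge p^N\text{ on }\phi(\partial R),\qquad|Q(\phi(x_1))|\le1. \]
Let $h\in\cO(R)$, and apply Lemma \ref{lem.max} on $R_k$ to $h^A$ and $Q^{-B}$, for integers $A,B>0$. With $s=p^{BN/A}$ we obtain
\[ |h(x_1)|\le\max(s^{-1}\|h\|_R,\ s\|h\|_{\Sigma_k}). \]
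These $s$ are dense in $[1,\infty)$, and optimizing gives
\begin{equation}\label{eq.two}
|h(x_1)|^2\le\|h\|_R\,\|h\|_{\Sigma_k}.
\end{equation}

Choose a connected, relatively compact open set $O$ containing $R$ and $x$, and put $\Xi=\phi(\overline O)$. Take any sequences $b_n,b_n'$ of $\Xi$-norm at most $1$, and put $h_n=\delta_n(b_n,b_n')$. By \eqref{eq.key}, $h_n=O(M^n)$ on each affinoid in $O$, where $M=\|z\|_\Xi$. At a point of $\Sigma_k$ we may first translate $z$ by a nearest element of $\Zp$, so \eqref{eq.key} gives $h_n=O(p^{(1-k)n})$ there. By \eqref{eq.two},
\[ \limsup_n|h_n(x_1)|^{2/n}\le Mp^{1-k}. \]
As $k$ is arbitrarily large, the left side is $0$. By Lemma \ref{lem.potential}(2) the same holds at $x$. The sequences were arbitrary, so the lemma follows.
\end{proof}

\subsection{Construction of the ring homomorphism}

\begin{proof}[Proof of Proposition \ref{prop.main}]
Let $x\in X_U$ have type 2, and put $L=\cH(x)$. After choosing a basis of $\Omega^1\otimes L$, evaluation of $\sigma$ at $x$ is a non-zero map $\lambda\colon\cO(Y_U)\to L$. The ring $\cO(Y_U)\otimes_{\Qp}L$ acts on such maps. Let $\mathfrak{n}$ be the set of its elements $\xi$ for which $\|\xi^n\lambda\|^{1/n}\to0$ in the norm dual to $\|\cdot\|_\Xi$, for some compact $\Xi\ni\phi(x)$. This condition persists when $\Xi$ is enlarged. All elements act by commuting bounded operators, so the binomial formula shows that $\mathfrak n$ is an ideal. It does not contain $1$.

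The functions congruent modulo $\mathfrak{n}$ to an element of $L$ form a subring of $\cO(Y_U)$. By Lemmas \ref{lem.capacity} and \ref{lem.scalar}, this subring contains the maximal ideal of every classical point in $\phi(X_U)$. Lemma \ref{lem.classical} gives one such point $a$. Applied to a component of $X_U\smallsetminus\phi^{-1}(a)$, it gives a second one. The curve $Y_U$ has a non-constant function, so it is non-compact and hence Stein. Thus the two maximal ideals are distinct, and their sum is $\cO(Y_U)$. We obtain a $\Qp$-algebra homomorphism
\[ \theta_x\colon\cO(Y_U)\to\cH(x),\qquad f-\theta_x(f)\in\mathfrak{n}. \]
It satisfies
\begin{equation}\label{eq.theta}
|\theta_x(f)|\le|f(\phi(x))|,
\end{equation}
since otherwise \eqref{eq.key} and Lemma \ref{lem.bezout}, with $S=f/\theta_x(f)$, would give $\lambda=0$.

The scalar $\theta_x(f)$ is unique, even after extending $L$. Hence the $\theta_x$ are compatible with shrinking $U$ and with the action of $\Pi_X$. A place above $x\in X$ therefore gives a homomorphism $\theta\colon\cA\to\overline{\cH(x)}$ with $\theta(\alpha(\gamma)f)=\gamma\theta(f)$ for $\gamma\in G_x$.

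Let $g\in\cA$, and choose $t_n\in\cA$ with $\log t_n=g/p^n$ and $t_{n+1}^p=t_n$. Take $U$ so small that $t_0\in\cO(Y_U)$. The $\theta(t_n)$ are compatible $p$-power roots of $\theta(t_0)$. By equivariance, the restriction of $\chi_g\circ\alpha$ to $G_{x_U}$ is $u$ times the Kummer character of $\theta(t_0)$. Here $u\in\Zp^\times$ compares our two trivializations of $\Zp(1)$ under $\theta$.

Approximate $\theta(t_0)\in\cH(x_U)$ by units defined near $x_U$. Their Kummer characters converge uniformly on $G_{x_U}$ to that of $\theta(t_0)$. So Lemma \ref{lem.sen} gives $\sigma(g)=u\,d\theta(t_0)/\theta(t_0)$ at $x_U$. By \eqref{eq.theta} we have $\log\theta(t_0)=\theta(g)$, and therefore
\[ \sigma(g)=u\,d\theta(g)\quad\text{at }x_U. \]

In particular $\sigma(f^n)=n\theta(f)^{n-1}\sigma(f)$ at $x_U$ for $f\in\cO(Y_U)$. If $\sigma(f)\neq0$, then $\theta(f)$ is the value of the meromorphic function
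\begin{equation}\label{eq.formula}
\theta(f)=\frac{\sigma(f^2)}{2\sigma(f)},
\end{equation}
which does not depend on the place. Meromorphic functions on $X_U$ embed in $\cH(x_U)$, so these identities hold globally. Since $\theta(f)^n\sigma(f)$ is holomorphic for all $n$, the function $\theta(f)$ has no poles. If $\sigma(f)=0$, write $f=(f+g_0)-g_0$.

We have obtained compatible, equivariant ring homomorphisms $\theta\colon\cO(Y_U)\to\cO(X_U)$ with $\sigma=u\,d\circ\theta$. They are continuous by \eqref{eq.theta}. Since $\sigma(C)=0$, they send $C$ into $K$.
\end{proof}

\subsection{End of the proof}\label{ss.end}

\begin{proof}[Proof of Theorem \ref{thm.main}]
(1)$\Rightarrow$(2). Let $\Gamma$ be the closure of the image of $F_*$, and let $m$ be the degree of $X\to Y_K$. Since $C$ is algebraically closed, $(Y_U)_K$ is connected. The space $F^*Y_U$ is finite flat of degree $m$ over it, so it has at most $m$ components. Thus $|\Gamma\backslash\Pi_Y/U|\le m$. Choose $U$ for which this number is maximal. Then $\Gamma\gamma U=\Gamma\gamma U'$ for all $\gamma$ and all $U'\subseteq U$. Intersecting over $U'$ gives $\Gamma\gamma U=\Gamma\gamma$. So $\Gamma$ is open of finite index.

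(2)$\Rightarrow$(3). If $U$ has infinite index, then $Y_U$ is Stein. Since $\kappa(\chi_g)=dg$, the infinite-dimensional space $\cO(Y_U)/C$ embeds in $\mathrm{Hom}_{\mathrm{cont}}(U,\Qp)$. So $U$ is not topologically finitely generated. For $U$ of finite index it suffices to treat $\Pi_Y$. By the second construction in \cite[\S4]{H1}, the pullback of $\mathbb{L}$ along a non-constant map $Y\to\PP^1_C$ has an infinite-dimensional space of extensions $\mathrm{Ext}^1(\Qp,-)$. This is impossible for a finite-dimensional representation of a topologically finitely generated group.

(3)$\Rightarrow$(1). By Lemma \ref{lem.tame}, $\alpha$ is neither bounded nor tame. The same is true if $X=\PP^1_K$ and $\alpha$ is non-trivial, so the argument will also prove the last assertion. Some $\alpha(I_x)$ is a non-trivial pro-$p$ group. By Proposition \ref{prop.fixed}(3) and Lemma \ref{lem.sen}, $\sigma\ne0$. So Proposition \ref{prop.main} applies.

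Put $\tau=\theta|_C$. Since $Y_U$ is Stein, the continuous homomorphism $\theta$ is the pullback along a unique morphism $F_U\colon X_U\to(Y_U)_K$. The $F_U$ are compatible and equivariant, so they descend to a morphism $F\colon X\to Y_K$. It is algebraic by GAGA, and it is non-constant because $\sigma\neq0$.

Identify $\Pi_Y$ with the fundamental group at the image of the base point of $X$. The images of the base points under the $F_U$ form a compatible system of elements $\eta_U\in\Pi_Y/U$. Such a system is a natural endomorphism $\eta$ of the fiber functor: $\eta(s)=\eta_Us$ whenever $U$ fixes $s$. Equivariance of the $F_U$ gives
\[ \eta\circ\alpha(\gamma)=F_*(\gamma)\circ\eta\qquad(\gamma\in\Pi_X). \]
It remains to show that $\eta$ is bijective on every $\Pi_Y$-set $S$, for then $\eta\in\Pi_Y$.

It is injective by Lemma \ref{lem.inj}, hence bijective on the finite set $\Pi_Y/\Gamma$, with $\Gamma$ as above. Its image in $S$ is $\Gamma$-stable, so it suffices to show that the image meets each $\Gamma$-orbit $S_0$. Now $S_0$ is the fiber over the trivial coset of a $\Pi_Y$-orbit $S_1\subseteq S\times\Pi_Y/\Gamma$. Choose $(s,e)\in S_1$ such that $\eta(e)$ is the trivial coset. By naturality $(\eta(s),\eta(e))\in S_1$, so $\eta(s)\in S_0$.

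Finally, we prove uniqueness. If $\alpha$ is conjugate to $F_*$, then $F$ lifts to equivariant maps $F_U$, and $\sigma(g)=u\,d(F_U^*g)$ for a unit $u$. So \eqref{eq.formula} expresses $F_U^*$ in terms of $\alpha$ alone. This determines $\tau$ and $F$.
\end{proof}

\section{Morphisms from higher-dimensional varieties to curves are detected as well}\label{s.higher}

Let $X/K$ now be a smooth connected projective variety of any positive dimension, and let $Y/C$ be a curve as before. The definitions of $X_U$, of $\sigma$ and of boundedness are unchanged. Call $\alpha\colon\Pi_X\to\Pi_Y$ \emph{tame} if its restriction along every $K$-morphism from a smooth projective curve to $X$ is tame.

\begin{theorem}\label{thm.higher}
The map $F\mapsto F_*$ is a bijection from the non-constant morphisms $X\to Y$ to the conjugacy classes of continuous homomorphisms $\Pi_X\to\Pi_Y$ that are neither bounded nor tame.
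\end{theorem}
\begin{proof}
We may assume that $\dim X\ge2$. Restricting to a curve on which $F$ is non-constant shows that $F_*$ is neither bounded nor tame, and that the closure of its image is open of finite index. Uniqueness is proved as before.

Let $\alpha$ be neither bounded nor tame. Then $\sigma(g_0)\ne0$ for some $g_0\in\cO(Y_{U_0})$. Consider a smooth connected complete intersection curve $X_0\subseteq X$ with a path between the base points. It comes with a tower $X_{0,U}\subseteq X_U$. Call $X_0$ a \emph{test curve} if $\sigma(g_0)$ pulls back to a non-zero form on $X_{0,U_0}$.

\emph{The restriction of $\alpha$ to a test curve is not bounded.} Suppose that it is. Fix a place of $X_0$, with associated fixed point $\tilde y$. Let $U\subseteq U_0$ be adapted to an affinoid neighborhood $V$ of the image of $\tilde y$ in $Y$. Such $U$ are cofinal as $V$ varies.

The curve $X_{0,U}$ is projective with ample normal bundle in $X_U$. The completion of $X_U$ along it is a regular formal scheme, finite \'etale over the completion of $X$ along $X_0$. By \cite[Theorem 6.7]{Ha}, the field of formal-rational functions on such a formal scheme has transcendence degree at most $\dim X$, and is finitely generated when equality holds. Hence the meromorphic functions on $X_U$ form a finite extension of $K(X)$.

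A subgroup $\Delta\subseteq\Pi_X$ of finite index therefore fixes this field pointwise, inside the union of the function fields of the tower. It then fixes every form $\sigma(g)$ with $g\in\cO(Y_U)$. For $\gamma\in\Delta$ we have $\sigma(g)=\sigma(\alpha(\gamma)g)$, so \eqref{eq.key} on $X_0$ gives, at the chosen place,
\[ \|\sigma(g)\|\le c_\gamma\min\big(|g(\tilde y_U)|,\ |g((\alpha(\gamma)^{-1}\tilde y)_U)|\big). \]
If the two points on the right were in different components of $V_U$, Lemma \ref{lem.runge} would give functions tending to $g_0$ at one and to $0$ at the other. This would force $\sigma(g_0)$ to vanish at the place. So all the points $(\alpha(\gamma)^{-1}\tilde y)_U$ lie in one fiber of a finite component. By Lemma \ref{lem.inj}, $\alpha^{-1}(U)$ has finite index. Thus $\alpha$ is bounded, a contradiction.

\emph{Construction of $\theta$.} Proposition \ref{prop.main} now applies on every test curve. By equivariance its homomorphisms descend to every level $U\subseteq U_0$. Let $v$ be a tangent vector at a classical point $x\in X_U$ with $\sigma(g_0)(v)\ne0$. By Bertini's theorem, $v$ is tangent to $X_{0,U}$ for some test curve. Evaluating at $x$ gives a continuous homomorphism $\theta_v\colon\cO(Y_U)\to K$ with
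\[ \sigma(f^n)(v)=n\,\theta_v(f)^{n-1}\sigma(f)(v). \]
Such $v$ are dense, so $3\sigma(f^2)^2=4\sigma(f)\sigma(f^3)$ as symmetric differentials. If $\sigma(f)\ne0$, unique factorization in the symmetric algebra shows that \eqref{eq.formula} defines a meromorphic function $\theta(f)$. It satisfies $\sigma(f^n)=n\theta(f)^{n-1}\sigma(f)$ for all $n$, so it is holomorphic. If $\sigma(f)=0$, put $\theta(f)=\theta(f+g_0)-\theta(g_0)$.

For finitely many given $f$ we have $\theta(f)(x)=\theta_v(f)$ for general $v$. So $\theta$ is a ring homomorphism. By additivity, the equality then holds for all $f$ and all $v$ with $\sigma(g_0)(v)\neq0$. It follows that $\theta$ is continuous, by the closed graph theorem. For $c\in C$ the function $\theta(c)$ is constant on every $X_{0,U}$, so its differential vanishes and $\theta(c)\in K$. By \eqref{eq.formula}, the maps $\theta$ are compatible and equivariant. The construction of $F$ and of the conjugating element in \S\ref{ss.end} now applies without change.
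\end{proof}

\begin{corollary}
Let $X/K$ be a smooth connected projective variety and $Y/C$ a smooth connected projective curve. If $\Pi_X\cong\Pi_Y$, then $C\cong K$ and $X\cong Y_K$.
\end{corollary}
\begin{proof}
Since $\Pi_Y$ is not compact, $X$ has positive dimension and the isomorphism is not bounded. Embed $X$ in $\PP^n_K$. The Lubin--Tate local system on $\PP^n_K$ has pointwise injective geometric Sen morphism \cite[Lemma 2]{H1}. So its pullback along a non-constant map from a curve $X_0\to X$ is non-trivial on discs. In particular, $\Pi_{X_0}\to\Pi_X$ is non-trivial, and by the proof of Lemma \ref{lem.tame} the isomorphism is not tame. By Theorem \ref{thm.higher} it is conjugate to some $F_*$. If $\dim X\ge2$, we can take $X_0$ mapping into the fiber over a point of $Y(C)$, and $F_*$ is not injective. So $X$ is a curve, and Corollary \ref{cor.main} applies.
\end{proof}

\begin{thebibliography}{99}

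\bibitem{ABBR} O.~Amini, M.~Baker, E.~Brugall\'e and J.~Rabinoff, \emph{Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta}, Res. Math. Sci. 2 (2015).

\bibitem{Au} B.~Aupetit, \emph{A primer on spectral theory}, Springer, 1991.

\bibitem{BR} M.~Baker and R.~Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Amer. Math. Soc., 2010.

\bibitem{dJ} A.~J. de Jong, \emph{\'Etale fundamental groups of non-Archimedean analytic spaces}, Compositio Math. 97 (1995), 89--118.

\bibitem{Du} A.~Ducros, \emph{La structure des courbes analytiques}, book manuscript.

\bibitem{FM} J.~Fresnel and M.~Matignon, \emph{Sur les espaces analytiques quasi-compacts de dimension 1 sur un corps valu\'e complet ultram\'etrique}, Ann. Mat. Pura Appl. 145 (1986), 159--210.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

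\bibitem{Ha} R.~Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968), 403--450.

\bibitem{H1} S.~Howe, \emph{The de Jong fundamental group of a non-trivial abelian variety is non-abelian}, arXiv:2512.09661.

\bibitem{H2} S.~Howe, \emph{The de Jong fundamental group of $\PP^1_C$ depends on $C$ and is not always topologically countably generated}, arXiv:2512.09651.

\bibitem{L13} E.~Lepage, \emph{Resolution of non-singularities for Mumford curves}, Publ. Res. Inst. Math. Sci. 49 (2013); arXiv:1111.5342.

\bibitem{LvdP} Q.~Liu and M.~van der Put, \emph{On one-dimensional separated rigid spaces}, Indag. Math. 6 (1995), 439--451.

\bibitem{M99} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem{M06} S.~Mochizuki, \emph{Semi-graphs of anabelioids}, Publ. Res. Inst. Math. Sci. 42 (2006), 221--322.

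\bibitem{MT} S.~Mochizuki and S.~Tsujimura, \emph{Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves}, RIMS preprint, 2023.

\bibitem{OAI} OpenAI, \emph{\'Etale covers with a prescribed exterior sheet} and \emph{The $p$-adic section conjecture}, preprints, 2026, github.com/openai/math.

\bibitem{vdP} M.~van der Put, \emph{The class group of a one-dimensional affinoid space}, Ann. Inst. Fourier 30 (1980), 155--164.

\bibitem{Ra} M.~Raynaud, \emph{Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar}, Invent. Math. 116 (1994), 425--462.

\bibitem{RC} J.~E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid spaces}, preprint, 2022.

\bibitem{S12} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012), 245--313.

\bibitem{S13} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013), e1.

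\bibitem{Ssur} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, Int. Press, 2013, 193--227.

\end{thebibliography}

\end{document}
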